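\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\db}{\bar\partial}
\newcommand{\DD}{{\mathbf D}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Codimension one blow up for critical Schr\"odinger maps without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $u_t=u\times\Delta u$ for maps $\R^2\to S^2$ near the lowest energy harmonic maps, with no symmetry assumption. We describe the flow of an open set of smooth data on a time interval that extends past the formation of singularities. The data that blow up form the common boundary of two disjoint open sets whose union is dense. All of them concentrate a harmonic map at the scale $(T-t)/\log^2(T-t)$. For all other data the harmonic map shrinks to a positive size, turns by an angle close to $\pi$ or $-\pi$, and grows back.
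\end{abstract}

\section{Introduction}

\subsection{Setting of the problem and statement of the result}

The subject of this paper is the Schr\"odinger map equation
\begin{equation}\label{SM}
u_t=u\times\Delta u,\qquad u|_{t=0}=u_0,\qquad u(x,t)\in S^2\subset\R^3,\quad x\in\R^2 .
\end{equation}
Its conserved energy $E(u)=\frac12\int|\nabla u|^2$ is scale invariant and satisfies $E(u)\ge4\pi|\deg u|$. We call $u$ smooth if $u-k\in H^\infty(\R^2)$, where $k=(0,0,1)$, and we use the coordinates
$$z=x_1+ix_2,\qquad w=\frac{u_1+iu_2}{1+u_3},\qquad \partial=\partial_z,\quad\db=\partial_{\bar z}.$$
The harmonic maps of degree one are the M\"obius maps, such as $w=c+a/(z-z_0)$. The size of this bubble is $|a|$, and its orientation is $\arg a$.

Smooth solutions exist locally in time \cite{SSB,DW,McG}, and globally if the energy is small \cite{BIKT1}. Most of what is known about large solutions concerns $m$-equivariant maps. For $m=1$ they scatter below the energy $4\pi$ \cite{BIKT2}. Near the harmonic maps there is no finite time blow up if $m\ge2$ \cite{GKT,GNT,BPT}, while for $m=1$ the harmonic map is unstable in the energy space \cite{BT}. In that class Merle, Rapha\"el and Rodnianski \cite{MRR} constructed smooth solutions concentrating at the scale $(T-t)/\log^2(T-t)$, by adjusting one parameter in the data. Perelman \cite{P} obtained a continuum of power rates. Jendrej, Xu, Yuan and Zhao \cite{JXYZ} recently constructed the higher quantized rates, and Yin \cite{Y} constructed infinite time bubble towers for $m\ge3$.

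These constructions leave two questions. Does the blow up survive perturbations that break the symmetry? And what happens to the nearby solutions for which the parameter has not been adjusted? On the basis of formal asymptotics and numerics, van den Berg and Williams \cite{BW} predicted the following picture for the Landau--Lifshitz--Gilbert family, including \eqref{SM}. Blow up has codimension one, with or without symmetry. A solution that misses it rotates quickly by the angle $\pi$ and expands again. A blow up solution should therefore be continued by reattaching the bubble with the opposite orientation.

In the presence of dissipation, blow up without symmetry was constructed by D\'avila, del Pino and Wei \cite{DPW} for the harmonic map heat flow, together with a codimension one stability result. Wei, Zhang and Zhou \cite{WZZ} constructed it for the damped Landau--Lifshitz equation. They point out that the damping is essential to their method, and they leave stability open. For wave maps see \cite{KMS}. A rotational instability along particular families of solutions was proved for the self-dual Chern--Simons--Schr\"odinger equation in \cite{KK}.

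We prove the picture of \cite{BW} for \eqref{SM} on an open set of data. Let $\delta_0>0$ be a small absolute constant. Fix any background $W\in C_0^\infty(\R^2,\C)$ with
\begin{equation}\label{W}
\|W\|_{H^3}\le\delta_0,\qquad b:=\db W(0)\ne0 .
\end{equation}
After a rotation of the sphere around $k$ we may assume that $\kappa_0:=4ib>0$. Our data consist of $W$ and a bubble of size about $\kappa_0t_0/|\log t_0|$, see \eqref{data}.

\begin{theorem}\label{main}
For every small $\delta>0$ and every sufficiently small $t_0>0$ there is a connected set $\U$ of smooth maps of degree one, open in the $H^4$ topology, with the following properties. Let $\B$ be the set of all $u_0\in\U$ whose solution does not remain smooth on $[0,2t_0]$.

\noindent(i) If $u_0\in\B$, the solution blows up at a time $T$ with $|T-t_0|\le\delta t_0$. There are $\xi\in\R^2$, a harmonic map $Q^*$ of degree one and $u^*\in k+H^2$ such that, as $t\to T$,
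\begin{equation}\label{profile}
u(t)-u^*-\Big[Q^*\Big(\frac{\cdot-\xi}{\la^*(t)}\Big)-Q^*(\infty)\Big]\to0\ \text{ in }\dot H^1\cap L^\infty,
\qquad\la^*(t)=\frac{T-t}{\log^2(T-t)} .
\end{equation}

\noindent(ii) If $u_0\in\U\setminus\B$, then for $0\le t\le2t_0$ and $|z|\le3/4$ the map $u(t)$ is within $C(|a(t)|+|z-z_0(t)|)^{1/2}$ of a bubble $w=c(t)+a(t)/(z-z_0(t))$. The function $a$ is continuous, does not vanish, and
\begin{equation}\label{line}
\big|\kappa_0^{-1}|\log t_0|\,a(t)-(t-t_0)\big|\le\delta t_0 .
\end{equation}
Thus $\U\setminus\B=\U_+\sqcup\U_-$, where on $\U_\pm$ the increment of $\arg a$ over $[0,2t_0]$ is $\pm\pi+O(\delta)$.

\noindent(iii) The sets $\U_\pm$ are open and nonempty, and $\B=\partial\U_+=\partial\U_-$ in $\U$. In particular $\B$ is nonempty and nowhere dense, and every path in $\U$ from $\U_+$ to $\U_-$ meets it.

\noindent(iv) Let $u_0\in\B$, and let $u_0^j\in\U\setminus\B$ converge to $u_0$ in $H^4$. A subsequence of the solutions converges in $C([0,2t_0],L^2_{loc})$ to a weak solution that extends $u$. For every $t\ne T$ this solution belongs to $k+H^2$, has energy $E(u_0)$, and carries a bubble with
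$$a(t)=\kappa_0|\log t_0|\,\frac{t-T}{\log^2|t-T|}\,(1+O(\delta)).$$
\end{theorem}

\begin{remark}
The energy on $\U$ is at most $4\pi+C\|W\|_{H^3}^2$. The theorem describes $\U$ on the interval $[0,2t_0]$. It does not classify all solutions with energy close to $4\pi$. Codimension one is meant in the sense of (iii): we do not prove that $\B$ is a differentiable manifold. Nor do we prove that the limit in (iv) is independent of the sequence.
\end{remark}

\subsection{Strategy of the proof}

We do not build an approximate solution. We estimate the Cauchy--Riemann derivative $\beta$ of $u$ and its covariant derivatives. This variable and the repulsive operator $H$ that governs it come from the equivariant theory \cite{CSU,GKT,RS,BT}. Covariant higher order variables were used for a related equation in \cite{KKO}.

In section 2 the similarity principle of Carleman, Bers and Vekua extracts the bubble from a bound on $\beta$. A Morawetz estimate for time differences shows that, near the bubble and on average in time, $\beta$ is a multiple of one explicit solution of $H\Theta=0$. The multiple is proportional to $\dot a$. Far from the bubble, $\beta$ is essentially a free wave with a point source of strength $\dot a$. This gives a Volterra equation for $\dot a$, the dispersive analogue of the equation found for the heat flow in \cite{BHK,DPW}.

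Section 3 treats the collapse. As in \cite{MRR}, we combine an $H^4$ energy estimate with a Morawetz estimate. After a near collapse the $H^4$ norm is of no use, since the available bound depends on the smallest size reached by the bubble. Section 4 controls the expansion using only $\|u_t\|_{L^2}$, uniformly in that size. In section 5 we show that the linearized flow moves $a$ in all directions, which proves that $\B$ is nowhere dense.

\section{Structure of the solution near a bubble}

\subsection{Preliminaries}

The life span of a smooth solution is bounded below in terms of $\|u_0-k\|_{H^3}$ \cite{SSB,DW,McG}. We also use the following standard consequences of the energy method. A solution remains smooth as long as $\nabla u\in L^2_tL^\infty_x$. The data whose solution is smooth on a given compact interval form an open set in $H^4$, and the flow is continuous from this set to $H^3$. Smooth finite dimensional families of data give smooth families of solutions.

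Throughout, $\chi$ is a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and $\|\cdot\|_q$ is the norm of $L^q(\R^2)$.

Each $T_uS^2$ is a complex line, with $iZ=u\times Z$. We write $Z\bar Z'$ for the Hermitian product and $\langle Z,Z'\rangle$ for its real part. Let $\DD=(D_1,D_2)$ and $D_t$ be the covariant derivatives, and set
$$D=D_1-iD_2,\quad\bar D=D_1+iD_2,\quad\alpha=\partial_1u-i\partial_2u,\quad\beta=\partial_1u+i\partial_2u,\quad V=u_t.$$
Equation \eqref{SM} gives
\begin{equation}\label{eqs}
V=iD\beta,\qquad\gamma:=\bar DV=D_t\beta,\qquad DV=D_t\alpha .
\end{equation}
We put $\sigma=D_tV$. If $h$ is the time or a parameter, the curvature of the sphere gives
$$[D_h,D]=\tfrac12(u_h\bar\beta-\bar u_h\alpha),\qquad[D_h,\bar D]=\tfrac12(u_h\bar\alpha-\bar u_h\beta).$$
Likewise $\bar DD=D_1^2+D_2^2-\frac14(|\alpha|^2-|\beta|^2)$, so that
\begin{equation}\label{boch}
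\|DZ\|_2^2=\|\DD Z\|_2^2+\tfrac14\int(|\alpha|^2-|\beta|^2)|Z|^2 .
\end{equation}
The same holds for $\bar D$ with the opposite sign. The norms $\|u-k\|_2$ and $\|\beta\|_2$ are conserved, and $E=4\pi\deg u+\frac12\|\beta\|_2^2$.

A linearized solution is a field $Y=\partial_hu$ coming from a family of solutions. Examples are $V$ and $\partial_ju$. With $\gamma_Y=\bar DY$ and $\sigma_Y=D_tY$ one has
\begin{equation}\label{lin}
\sigma_Y=iD\gamma_Y+\tfrac i2(|\beta|^2Y-\bar Y\alpha\beta),\qquad D_t\gamma_Y=\bar D\sigma_Y+G,\quad G=\tfrac12(V\bar\alpha-\bar V\beta)Y,
\end{equation}
and therefore
\begin{equation}\label{L2}
\Big|\frac d{dt}\|Y\|_2^2\Big|\le\int|\alpha||\beta||Y|^2 .
\end{equation}

Given $c,z_*\in\C$ and $\ell\in\C\setminus\{0\}$, we write
$$\la=|\ell|,\quad y=\frac{z-z_*}\ell,\quad r=|z-z_*|,\quad\varrho=\la+r,\quad v=\frac{1+\bar cw}{w-c}.$$
Here $v$ is a rotated stereographic coordinate. The bubble $Q$ with these parameters is the map $v=y$, that is, $w=c+(1+|c|^2)/(y-\bar c)$.

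Fix $\varphi\in C^\infty(S^2)$ equal to $0$ for $|w|\le1$ and to $1$ for $|w|\ge2$. Fix a smooth $2$-form $\varpi$ of integral one supported in $\{|w|\ge2\}$. Define
$$a=-\frac1\pi\int w\,\db(\varphi(u))\,dx,\qquad\zeta=\int z\,u^*\varpi .$$
For $u=Q$ we get $a=(1+|c|^2)\ell$ and $\zeta=z_*+m(c)\ell$, where $m(c)=\int_{S^2}v\varpi$. The variations of $a$ and $\zeta$ in a direction $Y$ are
\begin{equation}\label{var}
a'(Y)=-\frac1\pi\int\big(dw(Y)\,\db\varphi(u)-\db w\,d\varphi(Y)\big)dx,\qquad\zeta'(Y)=-\int dz\wedge u^*(\iota_Y\varpi).
\end{equation}

All the solutions below satisfy
\begin{equation}\label{H0}
\deg u=1,\quad\|u-k\|_2+\|\beta\|_2\les\delta_0,\quad\|V\|_2\le1,\quad|w|\le\delta_0^{1/4}\ \text{ for }|z|\ge\tfrac12 .
\end{equation}
With $\la$ given by the next lemma, put
$$\hat s=|\log\la|+\log(2+\|\nabla u\|_{C^{1/10}}).$$
We write $A\lea A'$ for $A\les\hat s^CA'$.

\begin{lemma}\label{bubble}
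Assume \eqref{H0}. Then $\|\DD\beta\|_2+\||\nabla u|\beta\|_2\les1$, $|\beta|\lea1$ and $|\dot a|+|\dot\zeta|\les1$. There is a bubble $Q$ with $|c|+\la\les\delta_0^{1/4}$ such that
\begin{gather}
|u-Q|\les\delta_0^{1/4}\varrho^{1/2},\qquad|\nabla(u-Q)|\lea\varrho^{-1/2}\qquad(|z|\le3/4),\label{close}\\
|\nabla u|\les\la\varrho^{-2}+\min(g_0,\hat s^2)\quad\text{on }\R^2,\qquad\text{where }\|g_0\|_4\les1,\label{grad}\\
a=(1+|c|^2)\ell+O(\la^{3/2}),\qquad\zeta=z_*+m(c)\ell+O(\la^{3/2}).\label{param}
\end{gather}
In particular $|w|\le1/2$ for $|y|\ge9$. If $\|\ell\,dv(Y)-d_0-d_1y\|_{L^2(|y|\le10,dy)}\le e$, then, up to errors $O(e+\la^{1/2}(|d_0|+|d_1|))$,
\begin{equation}\label{var2}
a'(Y)=-(1+|c|^2)d_1,\qquad\zeta'(Y)=-d_0-m(c)d_1 .
\end{equation}
Finally, if $|\zeta|\le1/8$, then $|w|\les\delta_0^{1/2}$ for $|z|\ge1/2$.
\end{lemma}

\begin{proof}
By \eqref{boch} and the Gagliardo--Nirenberg inequality for $|\beta|$,
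$$\|\DD\beta\|_2^2+\||\nabla u|\beta\|_2^2\les1+\delta_0^2\|\DD\beta\|_2^2 .$$
This proves the first bound, and $\|\beta\|_4\les\delta_0^{1/2}$. The logarithmic inequality of \cite{BG,BrW} gives $|\beta|\les\hat s^{1/2}$. By \eqref{var}, $|\dot a|+|\dot\zeta|\les\|V\|_2\|\nabla u\|_2$.

Write $\db w=f_0+f_2w^2$, where $f_0=\db w/(1+|w|^2)$ and $f_2=f_0\bar w/w$. We set these functions to zero where they are undefined, so that $|f_0|,|f_2|\le|\beta|$. On the unit disc, a contraction argument with the Cauchy transform solves
$$\db g=\begin{pmatrix}0&f_0\\-f_2&0\end{pmatrix}g,\qquad\|g-I\|_{C^{1/2}}\les\delta_0^{1/2},\qquad\|\nabla g\|_{L^q}\les q\|\beta\|_{L^q(|z|\le1)}\quad(q\ge4).$$
Let matrices act on the sphere by M\"obius transformations. We have
$$\db\big(g^{-1}(w,1)^t\big)=f_2w\,g^{-1}(w,1)^t,$$
and a similar identity in the chart $1/w$. Hence $g^{-1}\cdot w$ is meromorphic. It is $O(\delta_0^{1/4})$ for $|z|\ge1/2$, and it has exactly one pole because $\deg u=1$. So it equals $h(z)+a_1/(z-z_1)$ with $h$ holomorphic and $|h|+|a_1|\les\delta_0^{1/4}$.

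Define $Q=g(z_1)\cdot(h(z_1)+a_1/(z-z_1))$. Its parameters satisfy $\la\approx|a_1|$ and $|z_*-z_1|\les\la$. The first bound in \eqref{close} follows. For $|z|\le3/4$ the chain rule gives
$$|\nabla u|\les\la\varrho^{-2}+1+|\nabla g|,\qquad|\nabla(u-Q)|\les\varrho^{-1/2}+|\nabla g| .$$
For $|z|\ge5/8$ the Calder\'on--Zygmund inequality gives the corresponding $L^q$ bounds for $\nabla w$. Now take $q\approx\hat s$ and average over discs of radius $e^{-20\hat s}$, on which $\nabla u$ and $\nabla Q$ oscillate by $O(1)$. This proves \eqref{close} and \eqref{grad}.

In the variable $y$, the difference $u-Q$ is $O(\la^{1/2})$ in $W^{1,4}(|y|\le10)$. This gives \eqref{param}. By \eqref{var} it also reduces \eqref{var2} to the case $u=Q$, where $d_0+d_1y$ is the variation $\delta z_*=-d_0$, $\delta\ell=-d_1$. If $|\zeta|\le1/8$, then $|w|\le1/2$ for $|z|\ge1/4$, and the last assertion follows from the interior estimate $|w|\les\|\beta\|_4+\|u-k\|_2$.
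\end{proof}

Our data have $|\zeta|\le t_0$ and our time intervals have length $O(t_0)$. Therefore \eqref{H0} persists as long as $\|V\|_2\le1$.

\subsection{Inner region}

Let $Q$ be a fixed bubble, and suppose that on a disc around $z_*$
$$|u-Q|\le1/2,\qquad|u-Q|+\varrho|\nabla(u-Q)|\le e_0 .$$
Take the unit vector at $Q$ in the direction $\partial/\partial\,\mathrm{Re}\,v$, project it on $T_uS^2$, and normalize it. A section $Z$ then has a complex coordinate $f(y)$ in this frame. When $u=Q$, the operators $D$ and $\bar D$ in the variable $y$ are $2(\partial_y-\bar y\jy^{-2})$ and $2(\partial_{\bar y}+y\jy^{-2})$. Thus $H=-\bar DD$ acts on the $j$-th angular mode as
$$-\partial_{|y|}^2-\frac1{|y|}\partial_{|y|}+\mathcal V_j,\qquad\mathcal V_j=\frac{j^2}{|y|^2\jy^2}+\frac{(j-2)^2}{\jy^2}.$$
Every $\mathcal V_j$ is positive and decreasing.

For general $u$, the coordinates of $-\la^2\bar DDZ$ and $\la^2D_tZ$ differ from $Hf$ and $\la^2\partial_tf$ by
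\begin{equation}\label{frame}
O\big((e_0+e_0^2)(\jy^{-1}|\nabla_yf|+\jy^{-2}|f|)+\la^2|V||f|\big).
\end{equation}
Indeed, second derivatives of $u$ enter only through the divergence of the connection form, hence only through $\Delta u=-u\times V-|\nabla u|^2u$.

The function
\begin{equation}\label{Theta}
\Theta(y)=\frac y{\bar y}\Big((1+|y|^{-2})\log(1+|y|^2)-1\Big)
\end{equation}
satisfies $D\Theta=2y\jy^{-2}$ and $H\Theta=0$. Let
$$\|f\|_{[R]}^2=\sum_j\int_{|y|\le R}\big(|f_j'|^2+\mathcal V_j|f_j|^2\big)dy .$$
Then $\|\Theta\|_{[R]}^2\approx\log R$. By the logarithmic Hardy inequality, the norms of $\nabla f$ and $f/\jy$ in $L^2(|y|\le R)$ are at most $C\log R\,\|f\|_{[R]}$.

\begin{lemma}\label{linear}
Let $R,\Lambda\ge4$. In this lemma and its proof, $\lea$ hides powers of $\log(\Lambda R)$.

\noindent(i) If $\|f\|_{[2\Lambda R]}\le1$, then
$$\inf_{d\in\C}\|f-d\Theta\|_{[4R]}\lea\Lambda^{-1/2}+\|\jy Hf\|_{L^2(|y|\le2\Lambda R)}.$$

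\noindent(ii) Let $\partial_\tau f+iHf=\mathcal E$ for $|y|\le2\Lambda^4R$ and $|\tau|\le\Lambda^6R^2$. Assume that $\|f\|_{[2\Lambda^4R]}\le1$ and that the time average of $\|\jy\mathcal E\|_{L^2}^2$ is at most $e^2\le1$. Then
$$\frac1{\Lambda^6R^2}\int_0^{\Lambda^6R^2}\inf_{d\in\C}\|f(\tau)-d\Theta\|_{[4R]}^2\,d\tau\lea\Lambda^{-1}+e^{1/2}.$$
\end{lemma}

\begin{proof}
(i) On the modes $j\ne2$ we have $\mathcal V_j\ge\jy^{-2}$. On their sum use the identity
$$\|\phi f\|_{[\infty]}^2=\int\langle Hf,\phi^2f\rangle+\|f\nabla\phi\|_2^2,\qquad\phi=\langle y/R\rangle^{-1/2}\chi(|y|/\Lambda R).$$
The last term is at most $\frac12\|\phi f/\jy\|_2^2+C\Lambda^{-1}$, which gives the bound for these modes. On the mode $j=2$, let $\Theta$ denote the radial profile. Then
$$|y|\Theta^2(f_2/\Theta)'=-\int_0^{|y|}(Hf)_2\,\Theta\,x\,dx .$$
We take $d=(f_2/\Theta)(1)$ and integrate, using $\Theta\approx|y|^2$ near $0$ and $\Theta\approx\log|y|$ at infinity.

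(ii) Put $R_1=\Lambda^3R$, $h_0=\Lambda^4R^2$ and $g=\chi(|y|/\Lambda^4R)f$. Then $\|g\|_{[\infty]}\lea1$, and $g$ solves the equation on $\R^2$ with an error $\mathcal E'$ such that
$$e'(\tau):=\|\min(\jy,R_1)\mathcal E'\|_2\lea\|\jy\mathcal E\|_{L^2}+\Lambda^{-1}.$$
For $0\le h\le h_0$ let $g^h(\tau)=g(\tau)-g(\tau-h)$. Integrate the equation over $[\tau-h,\tau]$ and pair it with $g^h(\tau)$. Since $\|g/\min(\jy,R_1)\|_2\lea\Lambda$, we get
\begin{equation}\label{diff}
\|g^h(\tau)\|_2^2\lea h_0+\Lambda\int_{\tau-h}^\tau e'\lea R_1^2(\Lambda^{-2}+e).
\end{equation}
The Morawetz identity with the radial weight $\mathsf a=R_1(R_1^2+|y|^2)^{1/2}$ reads
$$\frac d{d\tau}\,\mathrm{Im}\int\overline{g^h}\,\nabla\mathsf a\cdot\nabla g^h
=\sum_j\int\big(2\mathsf a''|(g^h_j)'|^2-\mathsf a'\mathcal V_j'|g^h_j|^2\big)-\frac12\int\Delta^2\mathsf a\,|g^h|^2+\mathcal R,$$
where $|\mathcal R|\lea e'(\tau)+e'(\tau-h)$. The sum controls $\|g^h\|_{[R_1]}^2$; for $j=0$ near the origin we use the Poincar\'e inequality. Also $|\Delta^2\mathsf a|\les R_1^{-2}$, and the differentiated quantity is $\lea R_1\|g^h\|_2$. By \eqref{diff}, the average of $\|g^h\|_{[R_1]}^2$ over $[0,R_1^2]$ is therefore $\lea\Lambda^{-1}+e^{1/2}$.

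The same bound follows for $g-\tilde g$, where $\tilde g(\tau)$ is the mean of $g$ over $[\tau-h_0,\tau]$. On $|y|\le2\Lambda R$ we have $H\tilde g=i(g^{h_0}/h_0-\tilde{\mathcal E})$, where $\tilde{\mathcal E}$ is the corresponding mean of $\mathcal E$. On that disc $\|\jy g^{h_0}\|_{L^2}/h_0\lea\Lambda^{-2}$. It remains to apply (i) to $\tilde g$.
\end{proof}

\subsection{Self-similar region}\label{ss}

Let $\nu>0$ be small. To a small time scale $\ep$ we associate
$$s=|\log\ep|,\qquad\rho=\ep^{1/2+4\nu}.$$
The letter $\eta$ denotes small positive exponents that depend on $\nu$. Constants may depend on $W$ and $\nu$, except that those in $O(\nu)$, $O(\sqrt\nu)$ and $\ep^{-C\nu}$ do not depend on $\nu$.

Suppose that \eqref{H0} holds, that $\ep=\ep(t)$ with $|\dot\ep|\le1$, and that $\la+|\zeta-\xi|\les\ep$ for a fixed point $\xi$. Outside the bubble, $B=\db w$ satisfies
$$B_t=i\Delta B+\db\mathcal N,\qquad\mathcal N=-\frac{8i\,\bar w\,\partial w\,B}{1+|w|^2}.$$
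Let $\chi^\rho=\chi(|z-\xi|/\rho)$, and write $f_\rho=\rho^{-2}f((z-\xi)/\rho)$ for any function $f$. Fix a smooth radial $\psi$ of integral one supported in $\{1\le|z|\le2\}$. Set
$$P=\frac{\dot a}{4i},\qquad\mu=\int\psi_\rho B,\qquad\tilde B=(1-\chi^\rho)B+\chi^\rho\mu .$$
Then
\begin{equation}\label{Bt}
\begin{split}
&(\partial_t-i\Delta)\tilde B=S+F,\qquad F=(1-\chi^\rho)\db\mathcal N,\\
&S=\dot\mu\chi^\rho-(B-\mu)\partial_t\chi^\rho+2i\nabla\chi^\rho\cdot\nabla B+i(B-\mu)\Delta\chi^\rho,\\
&\dot\mu=\int(i\Delta\psi_\rho+\partial_t\psi_\rho)(B-\mu)-\int\db\psi_\rho\,\mathcal N .
\end{split}
\end{equation}
By lemma \ref{bubble}, in the region $|z-\xi|\ge\rho$ the functions $\nabla B$ and $|\nabla w|B$ are bounded in $L^2$, and $\nabla w$ is bounded in $L^4$. Also $|F|\les|\nabla w|(|\nabla B|+|\nabla w||B|)$. Hence, however small $\la$ is,
\begin{equation}\label{crude}
|\mu|\les s,\qquad|P|+\|S\|_1+\|F\|_{4/3}\les1 .
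\end{equation}

Now assume also that $\la\ge\ep^{1+\nu}$. Let $Q$ be a bubble such that
\begin{equation}\label{near}
|u-Q|\les\ep^\nu,\qquad\varrho|\nabla(u-Q)|\lea\ep^\nu\qquad(r\le2\ep^{1/2}).
\end{equation}
The bubble of lemma \ref{bubble} is one example. Let $f$ be the coordinate of $\beta$. The connection forms of $u$ and $Q$ differ by $O(|\nabla u|+\varrho^{-1})$, so $\|f\|_{[2\ep^{1/2}/\la]}\les s$. Define the defect
$$\dd=\ep^\nu+\inf_{d\in\C}\|f-d\Theta\|_{[4\rho/\la]} .$$

\begin{lemma}\label{match}
Under these assumptions let $c_1=-\dot a/(1+|c|^2)$, and let $V_*$ be the section with coordinate $2c_1y/(\ell\jy^2)$. Then
\begin{gather}
\|f+ic_1\Theta\|_{[4\rho/\la]}+\|V-V_*\|_{L^2(r\le4\rho)}\lea\dd,\label{m1}\\
|P|\les s^{-1/2}+\hat s^C\dd,\qquad\Big|\frac d{dt}\|V\|_2^2\Big|\les\frac{|P|^3+\hat s^C\dd}\la,\label{m2}\\
\mu=P\big(\log(\rho^2/\la^2)+O(1)\big)+O(\hat s^C\dd),\qquad\|S-P\,\Xi_\rho\|_1\lea\dd .\label{m3}
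\end{gather}
Here $\Xi\in C_0^\infty(\{|z|\le2\})$ is a fixed function with $\int\Xi=-4\pi i$.
\end{lemma}

\begin{proof}
Let $d$ attain the infimum. Since $V=iD\beta$, the coordinate of $V$ is $2idy/(\ell\jy^2)$ up to an error $\lea\dd$ in $L^2(r\le4\rho)$. In the chart $v$ this says $\ell v_t\approx idy$. So \eqref{var2} gives $|id-c_1|\lea\dd$, which proves \eqref{m1}.

The bound for $P$ follows from $\|V_*\|_{L^2(r\le\rho)}^2\approx|P|^2s$. Next insert \eqref{m1} and \eqref{grad} in \eqref{L2}. The main term is $\int\la\varrho^{-4}|P|^3\log(2+|y|)\,dx\les|P|^3/\la$. In the region $r\ge\rho$ we have $|\alpha||\beta|\lea\ep^{-8\nu}\le\dd/\la$. This proves \eqref{m2}.

For $r\approx\rho$, the change from the frame to the chart $w$ gives $B=-\frac14(1+|c|^2)(\bar y/y)f$, up to a factor that differs from $1$ by $\lea\ep^\nu$ in $C^1$ at the scale $\rho$. Thus
$$B=P\big(\log(|z-\xi|^2/\la^2)-1\big)+B',\qquad\|\nabla B'\|_{L^2}+\rho^{-1}\|B'\|_{L^2}\lea\dd$$
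on $\rho\le|z-\xi|\le2\rho$. This gives $\mu$. The logarithm is harmonic on the support of $\psi_\rho$, so \eqref{Bt} gives $\rho^2|\dot\mu|\lea\dd$. The term with $\partial_t\chi^\rho$ is $\lea\rho^2/\ep$ in $L^1$. The last two terms of $S$ yield
$$\Xi=2i\nabla\chi\cdot\nabla\mathsf l+i\,\mathsf l\,\Delta\chi,\qquad\mathsf l=\log|z|^2-\int\psi\log|z|^2 .$$
Its integral is $i\int\nabla\chi\cdot\nabla\mathsf l=-4\pi i$.
\end{proof}

\subsection{The initial data}

Fix $\theta\in(0,1/100)$, small compared with $\delta$, and put $s_0=|\log t_0|$. From now on $o(1)$ tends to zero with $t_0$. Let
$$\Phi(x)=(1+x^{-1})\big((1+x^{-1})\log(1+x)-1\big),\qquad\Psi(x)=\int_0^1\Phi(\tau x)\,d\tau .$$
These functions are smooth on $[0,\infty)$ and equal $\log x+O(1)$ at infinity, with the corresponding bounds on their derivatives. They satisfy
\begin{equation}\label{Phi}
(x\Psi)'=\Phi,\qquad x\Phi'+\frac{2\Phi}{1+x}=1 .
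\end{equation}
For $|\omega|\le10\theta$ define $u^\omega$ by
\begin{equation}\label{data}
w=W+\chi\Big(\frac{|z|}{\sqrt{t_0}}\Big)\Big[\frac{a_0}z+b\bar z\Big(\frac1{s_0}\Psi\Big(\frac{|z|^2}{|a_0|^2}\Big)-1\Big)\Big],\qquad a_0=-\frac{\kappa_0t_0}{s_0}e^{i\omega}.
\end{equation}

\begin{lemma}\label{init}
The maps $u^\omega$ satisfy \eqref{H0} with strict inequalities. Moreover $a=a_0(1+o(1))$, $|\zeta|<t_0$, and
\begin{gather}
\|V\|_2<1/2,\qquad\|\sigma\|_2\les s_0^C/t_0,\label{i1}\\
t_0^{-1/2}\|B-\db W\|_{L^2(|z|\ge t_0^{2/3})}+s_0^{1/2}\|\nabla(B-\db W)\|_{L^2(|z|\ge t_0^{2/3})}\les1 .\label{i2}
\end{gather}
\end{lemma}

\begin{proof}
For $\sqrt{t_0}\le|z|\le2\sqrt{t_0}$ we have $\Psi=s_0+O(\log s_0)$. Hence $|\nabla^j(w-W)|\les t_0^{(1-j)/2}s_0^{-1}\log s_0$, which is enough in that annulus.

For $|z|\le\sqrt{t_0}$ put $x=|z|^2/|a_0|^2$ and $\varrho=|a_0|+|z|$. Write $\mathcal O^l$ for a function whose $j$-th derivatives are $O(s_0^C\varrho^{l-j})$. Then
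$$q:=zw=a_0+\mathcal O^2,\qquad B=bs_0^{-1}\Phi(x)+(\db W-b)=bs_0^{-1}\Phi(x)+\mathcal O^1 .$$
So $w$ has one simple pole, $B$ is bounded, and $|\nabla B|\les1+(s_0\varrho)^{-1}$. This proves everything except the bounds on $V$ and $\sigma$. In terms of $q$, the equation is
$$q_t=4i(z\partial B+\Gamma B),\qquad zB=\db q,\qquad\Gamma=\frac{2\bar q(q-z\partial q)}{|z|^2+|q|^2}=\frac2{1+x}+\mathcal O^1 .$$
By \eqref{Phi}, $q_t=\kappa_0/s_0+\mathcal O^1$. Hence $zB_t$, $z^2\partial B_t$ and $z\Gamma_t$ are $O(s_0^C)$, and so is $zq_{tt}$. Since $|z|^2+|q|^2\approx\varrho^2$, we obtain
$$|V|\les\frac{|q_t|}\varrho\les\frac1{s_0\varrho}+s_0^C,\qquad|\sigma|\les\frac{|zq_{tt}|+|q_t|^2}{\varrho^2}\les\frac{s_0^C}{\varrho^2}.$$
This gives \eqref{i1}.
\end{proof}

We take for $\U$ any connected $H^4$ neighborhood of the arc $\{u^\omega\}$, open among smooth maps, on which the conclusions of lemma \ref{init} hold with slightly larger constants.

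\section{The collapse}

\subsection{Main proposition}

Set
$$p(\ep)=\frac{s_0}{s^2},\qquad\Pi(\ep)=\ep p(\ep),\qquad X(\ep)=\frac{s^{1/4}p}\ep+t_0^{-(1+\nu)/2}\ep^{-1/2}.$$
For $\ep\les t_0$ we have $\Pi'=p(1+2/s)$ and $X\le\ep^{-1-\nu}$. Also $\ep^{1/2}X$ increases as $\ep$ decreases.

\begin{proposition}\label{collapse}
Let $C_0\ge1$. Take $\nu$ small, and then $t_0$ small. Let $u_0\in\U$ and $C_0^{-1}t_0\le T\le C_0t_0$. Assume that $u$ is smooth on $[0,t_*]$, where $t_*<T$, and that on this interval
\begin{equation}\label{H}
C_0^{-1}\Pi(\ep)\le|a(t)|\le C_0\Pi(\ep),\qquad\ep=T-t .
\end{equation}
Then on $[0,t_*]$
\begin{equation}\label{concl}
\|V\|_2\le3/4,\qquad\|\sigma\|_2=o(X),\qquad|\dot a-\kappa_0p|\le\theta\kappa_0p .
\end{equation}
If \eqref{H} holds on $[0,T)$, then \eqref{profile} holds.
\end{proposition}

Constants may now depend on $C_0$. By continuity it is enough to prove \eqref{concl} under the assumptions
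\begin{equation}\label{boot}
\|V\|_2\le1,\qquad\|\sigma\|_2\le X,\qquad|\dot a|\le2\kappa_0p .
\end{equation}
The first two hold at $t=0$ by \eqref{i1}. The third is checked at $t=0$ in subsection \ref{speed}. We take $\xi=\zeta(t_*)$, so that $|\zeta-\xi|\les\ep$.

With section 5 in mind, we estimate at the same time any linearized solution such that
\begin{equation}\label{bootY}
\|Y\|_2\le n\ep^{-\nu},\qquad\|\sigma_Y\|_2\le nX
\end{equation}
for a positive function $n(t)$. The case $Y=V$ corresponds to $n=1$.

\subsection{Elliptic estimates}

Let $\tilde\varrho=\min(\varrho,\rho)$. As functions with values in $\R^3$,
$$\Delta u=-u\times V-|\nabla u|^2u,\qquad\Delta Y=-u\times\sigma_Y-Y\times V-2(\nabla u\cdot\nabla Y)u-|\nabla u|^2Y .$$
Rescale a disc of center $x$ and radius $\tilde\varrho(x)/4$ to unit size. By \eqref{grad}, $\nabla u$ becomes bounded in $L^4$. The $L^2$ norms of $V$ and $\sigma$ are multiplied by $\tilde\varrho$ and $\tilde\varrho^3$, and $\rho^2X\le1$. Interior estimates then bound successively $u$ in $H^2$, $V$ and $Y$ in $H^2$, and $u$ in $H^4$. Therefore
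\begin{equation}\label{reg}
\tilde\varrho|\nabla u|+\tilde\varrho^2|\nabla^2u|+\tilde\varrho|V|+\|\tilde\varrho\nabla V\|_2+\|\tilde\varrho^2\nabla^2V\|_2\les1,\qquad\tilde\varrho|Y|\les n\ep^{-\nu}.
\end{equation}
In particular $\hat s\approx s$.

For $r\gtrsim\rho$, \eqref{grad} gives $|\nabla u|\les\ep^{-C\nu}$. We use the equation for $\Delta u$ on three nested exterior regions, subtracting a constant from $u$ before cutting off. Together with \eqref{reg} this gives
\begin{equation}\label{outer}
\|\nabla^{2+j}u\|_{L^2(r\ge\rho/2)}\les\rho^{-j}\ep^{-C\nu}\quad(j=0,1,2),\qquad\|F\|_{H^1}\les\ep^{-2/3},\quad\|F\|_{H^2}\les\ep^{-C}.
\end{equation}
By \eqref{lin}, $\|D\gamma_Y\|_2\lea n\ep^{-1-\nu}$. Since $\|\gamma_Y\|_2^2\le\|Y\|_2\|D\gamma_Y\|_2$, \eqref{boch} gives
\begin{equation}\label{gam}
\|\gamma_Y\|_2\les n\ep^{-1/2-2\nu},\qquad\|\gamma_Y\|_q\les_qn\ep^{-1-2\nu}\quad(2\le q<\infty).
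\end{equation}
Now apply lemma \ref{linear}(i) to $\beta$, with $R=\rho/\la$ and $\Lambda=\ep^{-\nu}$. We have $-\bar DD\beta=i\gamma$, and $\|\varrho\gamma\|_{L^2(r\le2\Lambda\rho)}\les\ep^\nu$ by \eqref{gam} with $q=1/\nu$. Using \eqref{frame} we obtain
\begin{equation}\label{dsmall}
\dd\les\ep^\eta .
\end{equation}
The bound on $\dot a$ in \eqref{boot} has not been used so far.

Let $L=\ep^{-1/100}$, and call $\mathcal C=\{|y|\le L\}$ the core. Interpolate \eqref{m1} with \eqref{reg}, using the logarithmic inequality for $\beta$. In $\mathcal C$ we get
\begin{equation}\label{core}
\begin{split}
&\ell v_t=c_1y+O(\ep^\eta\jy),\qquad|\beta|\les p\log(2+|y|),\\
&|\nabla u|\les\mathsf w:=\frac1{\la\jy^2},\qquad|V|+|\nabla u||\beta|\les\frac1{\ep\jy}.
\end{split}
\end{equation}
Outside $\mathcal C$, \eqref{reg} gives
\begin{equation}\label{out}
|\nabla u|+|V|+n^{-1}|Y|\les\ep^{-1+1/200}.
\end{equation}
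Finally, \eqref{boch} for $\bar D$ gives $\|\DD V\|_2\les\|\gamma\|_2+\||\alpha|V\|_2\les\ep^{-1}$.

\subsection{Control of the higher regularity}

\begin{lemma}\label{energy}
Suppose that on $[t_2,t_*]$ we have \eqref{bootY}, $|\dot n|\le n/(10\ep)$, and $|Y|\les n/(\ep\jy)$ in $\mathcal C$. Then on this interval
$$\|\sigma_Y(t)\|_2^2\le\|\sigma_Y(t_2)\|_2^2+o(1)(nX)^2(t).$$
\end{lemma}

\begin{proof}
By \eqref{core} and \eqref{out},
\begin{equation}\label{small}
\||Y|(|V|+|\nabla u||\beta|)\|_2\les np/\ep=o(nX).
\end{equation}
We have $|\alpha|\gtrsim1/\la$ for $|y|\le1$. So \eqref{lin}, \eqref{boch}, \eqref{gam} and Hardy's inequality give
\begin{equation}\label{gam2}
\|\DD\gamma_Y\|_2+\||\nabla u|\gamma_Y\|_2+\|\mathsf w\gamma_Y\|_{L^2(\mathcal C)}\les nX .
\end{equation}
The same bounds hold for $\gamma$ with $n=1$.

Differentiating \eqref{lin} we find $D_t\sigma_Y=iD\bar D\sigma_Y+iDG+\mathcal R$, where
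$$|\mathcal R|\les|\nabla u|(|\beta||\sigma_Y|+|V||\gamma_Y|+|Y||\gamma|)+|Y||\beta||\DD V| .$$
The term $iDG$ is too large to be estimated directly. However, $\bar D\sigma_Y=D_t\gamma_Y-G$, so
$$\int\langle iDG,\sigma_Y\rangle=-\int\langle iG,D_t\gamma_Y\rangle .$$
Consequently $\mathcal J=\frac12\|\sigma_Y\|_2^2+\int\langle iG,\gamma_Y\rangle$ satisfies $\dot{\mathcal J}=\int\langle\mathcal R,\sigma_Y\rangle+\int\langle iD_tG,\gamma_Y\rangle$. Thus
\begin{equation}\label{dJ}
\begin{split}
|\dot{\mathcal J}|\les&\int|\nabla u|\big(|\beta||\sigma_Y|^2+|V||\gamma_Y||\sigma_Y|+|Y||\gamma||\sigma_Y|+|Y||\sigma||\gamma_Y|\big)\\
&+\int|Y||\DD V|\big(|\beta||\sigma_Y|+|V||\gamma_Y|\big).
\end{split}
\end{equation}
The correction in $\mathcal J$ is $o((nX)^2)$, by \eqref{small} and \eqref{gam2}.

Outside $\mathcal C$, estimate the first factor of each integral by \eqref{out}. Put $\gamma$ and $\gamma_Y$ in $L^{1/\nu}$, and the accompanying factor $V$ or $Y$ in $L^{2/(1-2\nu)}$. The total is $O(n^2\ep^{-3+1/200-C\nu})=o((nX)^2/\ep)$.

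In $\mathcal C$ we have $|Y||\beta|\les np/\ep$ and $|Y||V|\les\mathsf wnp/\ep$. So the second integral is $O(s^{-1/4}(nX)^2/\ep)$. The first is bounded by
\begin{equation}\label{quad}
\frac C\ep\int_{\mathcal C}\jy^{-1}\big(|\sigma_Y|+\mathsf w|\gamma_Y|+n|\sigma|+n\mathsf w|\gamma|\big)^2dx .
\end{equation}
For any $R_0$, the region $|y|\ge R_0$ contributes $O((nX)^2/(\ep R_0))$.

We claim that the region $|y|\le R_0$ contributes $o((nX)^2/\ep)$ on average in time. Fix a large $M\ge R_0$. On an interval of length $2M^8\la^2$, freeze $Q$, $n$ and $X$ at one time. Since $|V|\les1/\ep$ in the core and $\la^2/\ep=o(1)$, \eqref{reg} shows that \eqref{frame} holds for $|y|\le2M^5$ with $e_0=o(1)$. By \eqref{lin},
$$D_t\gamma_Y-i\bar DD\gamma_Y=G+\tfrac i2\bar D(|\beta|^2Y-\bar Y\alpha\beta).$$
On $|y|\le2M^5$ we have $\|\DD\beta\|_{L^2}\les_Mp$ by \eqref{m1}, and $\|\DD Y\|_{L^2}\les_Mn/\ep$ by \eqref{gam} and the ellipticity of $\bar D$. Hence the right hand side has $L^2$ norm $O_M(np/(\la\ep))=o(nX/\la)$ there.

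Lemma \ref{linear}(ii), with $R=\Lambda=M$ and $e=o(1)$, therefore applies to the coordinate $f$ of $\gamma_Y/(CnX)$. The minimizing $d$ satisfies $|d|^2\log M\les1$. So, over the second half of the interval, the average of $\|f\|_{[R_0]}^2$ is $O(\log R_0/\log M)+o(1)$. This controls $\mathsf w\gamma_Y$, and also $\sigma_Y$ by \eqref{lin} and \eqref{small}. The same argument applies to $\gamma$ and $\sigma$. The claim follows since $M$ is arbitrary.

Cover $[t_2,t]$ by such half intervals. The two end pieces contribute $o((nX)^2)$. Since $R_0$ is arbitrary, we obtain
$$\mathcal J(t)-\mathcal J(t_2)\le o(1)\int_{t_2}^t\frac{(nX)^2}\ep\,dt'+o((nX)^2).$$
The integral is $O((nX)^2(t))$, because $\ep^{1/3}nX$ increases with $t$.
\end{proof}

With $Y=V$, this lemma and \eqref{i1} give $\|\sigma\|_2=o(X)$. By \eqref{m2} and \eqref{dsmall}, $\|V\|_2^2$ changes by at most $C\int p^2\,d\ep/\ep\les1/s_0$. This proves the first two bounds in \eqref{concl}.

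\subsection{Control of the speed}\label{speed}

We begin with the free evolution of the data. Let $f=\tilde B(0)-\db W$. By \eqref{i2}, the Poincar\'e inequality and \eqref{outer},
$$\|f\|_2\les t_0^{1/2},\qquad\|\nabla f\|_2\les s_0^{-1/2},\qquad\|\nabla^2f\|_2\les t_0^{-1/2-C\nu}.$$
The constant in the middle bound does not depend on $\nu$. Split the Fourier integral at $N_1=t_0^{-1/2+\nu}$ and $N_2=t_0^{-1/2-(C+1)\nu}$. This gives
$$\|\hat f\|_1\les N_1\|f\|_2+(\log(N_2/N_1))^{1/2}\|\nabla f\|_2+N_2^{-1}\|\nabla^2f\|_2=O(\sqrt\nu).$$
Hence
\begin{equation}\label{free}
e^{it\Delta}\tilde B(0)=b+O(\sqrt\nu)\qquad\text{for }t+|z|^2\les t_0 .
\end{equation}
In particular $\mu(0)=b+O(\sqrt\nu)$. By \eqref{m3}, \eqref{dsmall} and \eqref{H},
\begin{equation}\label{mu}
\mu=P\big((1-8\nu)s+O(\log s)\big)+O(\ep^\eta).
\end{equation}
So the last inequality in \eqref{boot} holds strictly at $t=0$.

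Fix a smooth $\vartheta$ of integral one supported in the unit disc. For $0\le t_1\le t_*$ let $\ep=T-t_1$, and let $s,p,\rho$ correspond to $\ep$. For $0\le t-t_1\les\ep$ define
$$\mathcal W(t_1,t)=\int\vartheta_\rho\,e^{i(t-t_1)\Delta}\tilde B(t_1),\qquad
\mathcal L(t_1,t)=\mathcal W(t_1,t)+\int_0^{t_1}\frac{P(t')\,dt'}{t-t'+\rho^2}.$$
Note that $\mathcal W(t_1,t_1)=\mu(t_1)$. The times $t>t_1$ will be used in section 4.

\begin{lemma}\label{volt}
The number $b_*=\mathcal L(t_*,t_*)$ satisfies $b_*=b+O(\sqrt\nu)$, and
$$\mathcal L(t_1,t)=b_*+O(p)+O(\sqrt\nu)\,\mathbf 1_{s\le8s_0}.$$
\end{lemma}

\begin{proof}
Primes refer to the time $t'\le t_1$. Let $K=e^{i(t-t')\Delta}\vartheta_\rho$, so that $|K|\les(t-t'+\rho^2)^{-1}$. By Duhamel's formula,
$$\mathcal L(t_1,t)=\int\vartheta_\rho\,e^{it\Delta}\tilde B(0)+\int_0^{t_1}I(t')\,dt',\qquad I(t')=\int K(S+F)(t')+\frac{P(t')}{t-t'+\rho^2}.$$
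We have $\rho^2\le\rho'^2\les t-t'+\rho^2$. The free kernel and $\int\Xi=-4\pi i$ give
$$\int K\,\Xi_{\rho'}=-\frac1{t-t'+\rho^2}+O\Big(\frac{\rho'^2}{(t-t'+\rho^2)^2}\Big).$$
By \eqref{outer} and the logarithmic inequality, $|\int KF|\les\ep'^{-3/4}$. With \eqref{m3} we get
$$|I(t')|\les\frac{p'\rho'^2}{(t-t'+\rho^2)^2}+\frac{\ep'^\eta}{t-t'+\rho^2}.$$
Fix a large $N$. The times with $\ep'\le\ep^{1/N}$ contribute $O(p)$, both to $\mathcal L(t_1,t)$ and to $\mathcal L(t_*,t_*)$.

For $\ep'\ge\ep^{1/N}$ we compare the two integrands. In both of them the elapsed time is $\ep'+O(\ep)$, and the test function is supported within $\ep^{1/2}$ of $\xi$. They therefore differ by $O(\ep^{1/4}\ep'^{-C})$. For $S$ this follows from the explicit kernel, and for $F$ from its $H^2$ bound. For $N$ large the total is $O(\ep^{1/8})$.

In the same way the two free terms differ by $O(\ep^{1/4}t_0^{-1})$, which is $O(p)$ if $s\ge8s_0$. They always differ by $O(\sqrt\nu)$, by \eqref{free}. Finally, the case $t=t_1=0$ gives the value of $b_*$.
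\end{proof}

Regard $P$ as a function of $s$, and let $\mathcal Z(s)=b_*-\int_0^{t_1}P\,dt'/\ep'$. Then $\mathcal Z'=-P$. For $\ep'\ge2\ep$, the kernel in $\mathcal L$ equals $1/\ep'+O(\ep/\ep'^2)$. So lemma \ref{volt} gives
\begin{equation}\label{WZ}
\mathcal W(t_1,t)+\int_{\ep\le\ep'\le\min(2\ep,T)}\frac{P(t')\,dt'}{t-t'+\rho^2}=\mathcal Z(s)+O(p)+O(\sqrt\nu)\,\mathbf 1_{s\le8s_0}.
\end{equation}
The mass of the kernel in \eqref{WZ} is at most $8\nu s+O(1)$. It equals $8\nu s+O(1)$ if $t=t_1$ and $2\ep\le T$.

Take $t=t_1$, use \eqref{mu}, and put $\mathsf e=sP-\mathcal Z$. For $s\le8s_0+1$ we get $\mathsf e=O(\sqrt\nu)$. For larger $s$, note that $sP(s')=\mathcal Z(s)+\mathsf e(s')+O(p)$ when $|s'-s|\le1$. Hence
$$|\mathsf e(s)|\le9\nu\sup_{[s-1,s]}|\mathsf e|+Cp\log s .$$
By iteration,
\begin{equation}\label{e}
|\mathsf e(s)|\le Cp\log s+O(\sqrt\nu)\,e^{-(s-8s_0)_+}.
\end{equation}
Now $(s\mathcal Z)'=-\mathsf e$ and $s^2P=s\mathcal Z+s\mathsf e$. So \eqref{e} shows that both $s\mathcal Z$ and $s^2P$ equal $s_0(b+O(\sqrt\nu))$. For $\nu$ small this is the last bound in \eqref{concl}. Returning to \eqref{WZ}, we also obtain
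\begin{equation}\label{wind}
\mathcal W(t_1,t)=sp\,(b+O(\sqrt\nu)),\qquad0\le t-t_1\les\ep .
\end{equation}

\subsection{End of the proof of proposition \ref{collapse}}

Suppose that \eqref{H} holds on $[0,T)$. Let $t_*\to T$ along a sequence on which $b_*$ converges. Then \eqref{e} holds for all $s$. Thus $s\mathcal Z$ converges and $s\mathsf e\to0$. Consequently $s^2\dot a$ has a limit $\kappa\ne0$, and $a(t)/\la^*(t)\to-\kappa$.

Let $\xi=\lim\zeta(t)$. Since $\|V\|_2\le1$, $u(t)$ has a limit $u^*$ in $k+L^2$. Outside any disc around $\xi$, \eqref{reg} bounds $\|V\|_{L^\infty}$ and $\|\nabla V\|_{L^2}$ by $C/\rho$, which is integrable in time. So the convergence holds there in $H^1\cap L^\infty$.

On $R\la\le r\le r_1$, both $\|u-Q(\infty)\|_{L^\infty}$ and $\|\nabla u\|_{L^2}$ are $O(R^{-1}+r_1^{1/2})$, by lemma \ref{bubble}. In particular $c(t)$ converges. On $r\le R\la$ we have \eqref{close}.

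By \eqref{var2} and \eqref{core}, $\dot\zeta=m(c)\dot a/(1+|c|^2)+O(\ep^\eta)$. Integrating up to $T$ and comparing with \eqref{param}, we get $(z_*-\xi)/\la\to0$. This proves \eqref{profile}.

Finally, \eqref{grad} gives $\nabla u^*\in L^4$. So $\Delta u^*$ agrees with an $L^2$ function outside $\xi$. A point is removable for $H^1$, and therefore $u^*\in k+H^2$. \qed

\section{The expansion}

\begin{proposition}\label{expand}
In the setting of proposition \ref{collapse}, let $\ep_*=T-t_*$. Assume that $t_0/2\le t_*\le2t_0$ and $a(t_*)=\kappa_0\Pi(\ep_*)e^{\pm i\pi/4}$. Put $\tilde\ep(t)=\ep_*+|t-t_*|$. Then $u$ is smooth on $[0,2t_0]$, and for $t_*\le t\le2t_0$
\begin{equation}\label{exp}
\|V\|_2\le1,\qquad\big|a(t)-a(t_*)-\kappa_0\big(\Pi(\tilde\ep(t))-\Pi(\ep_*)\big)\big|\le\theta\kappa_0\Pi(\tilde\ep(t)).
\end{equation}
In particular $\mathrm{Re}\,a(t)\ge\frac12\kappa_0\Pi(\tilde\ep(t))$.
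\end{proposition}

No lower bound on $\ep_*$ is assumed. We again argue by continuity. Suppose that $u$ is smooth up to a time $t_2\le2t_0$, and that on $[t_*,t_2]$
\begin{equation}\label{boot2}
\|V\|_2\le1,\qquad\tfrac14\kappa_0\Pi(\tilde\ep)\le|a|\le4\kappa_0\Pi(\tilde\ep).
\end{equation}
Then $\la\approx\Pi(\tilde\ep)$ on all of $[0,t_2]$. Set
$$\ep=\min(2\tilde\ep(t_2),T),\qquad t_1=T-\ep,\qquad J=[t_1,t_2].$$
We have $|J|\approx\ep\approx\tilde\ep(t_2)$ and $t_*-t_1\gtrsim\ep$. On $J$ we use subsection \ref{ss} with this constant $\ep$ and with $\xi=\zeta(t_*)$.

Call $t\in J$ good if $t\ge t_1+2\ep^{1+2\nu}$ and $\tilde\ep(t)\ge\ep^{1+\nu/20}$. The remaining times have measure $O(\ep^{1+\nu/20})$. If $t$ is good, then $\la\ge\ep^{1+\nu/10}$ on the window $I=[t-2\ep^{1+2\nu},t]$.

\subsection{Control of the defect}

Fix such a window, and let $Q$ be the bubble of lemma \ref{bubble} at its right end. Since $\|V\|_2\le1$, the map $u$ changes on $I$ by at most $|I|/\la\les\ep^\nu$ in $L^2(|y|\le1,dy)$. So the bubbles at the other times of $I$ differ from $Q$ by M\"obius transformations within $O(\ep^\nu)$ of the identity. By \eqref{close}, condition \eqref{near} holds on $I$ with this fixed $Q$.

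There is no longer a pointwise bound on $\hat s$. We bound it on average, using Strichartz estimates on intervals whose length depends on the frequency, as in \cite{BGT}. Let $f$ be one of the functions $\chi(|y|/20)v$ and $(1-\chi(|y|/10))w$. Both are bounded on $I$. We have $\|\Delta u\|_2\les1+\|\nabla u\|_4^2\les\ep^{-C}$, and a product of two $H^1$ functions lies in $H^{1/2}$. Hence
$$\|f\|_{H^2}+\|(\partial_t-i\Delta)f\|_{H^{1/2}}\les\ep^{-C}.$$
Let $f_N$ be the part of $f$ at dyadic frequency $N\ge1$. On an interval of length $N^{-3/2}$, the $L^3_tL^6_x$ Strichartz estimate and Bernstein's inequality give $\|\nabla f_N\|_{L^3L^\infty}\les N^{-2/3}\ep^{-C}$. Summing over $O(N^{3/2})$ intervals gives the bound $N^{-1/6}\ep^{-C}$ on $I$. Therefore
\begin{equation}\label{str}
\int_I\|\nabla u\|_{C^{1/10}}^3\,dt\les\ep^{-C},\qquad\frac1{|I|}\int_I\hat s^{\,q}\,dt\les_qs^q\quad(q<\infty).
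\end{equation}

Now apply lemma \ref{linear}(ii) to the coordinate of $\beta/(Cs)$, with $R=\rho/\la$ and $\Lambda=\ep^{-\nu}$. In the original variables, the region in that lemma is exactly $I\times\{r\le2\ep^{1/2}\}$. The equation is $D_t\beta=i\bar DD\beta$. By \eqref{frame} and \eqref{near}, its error satisfies $\|\jy\mathcal E\|_{L^2}\lea\ep^\nu$. So \eqref{str} allows $e=\ep^{\nu/2}$, and the average of $\dd^2$ over the second half of $I$ is $O(\ep^\eta)$.

Cover the good times by such half windows, with bounded overlap. Let $\dd'=\hat s^C\dd$ at good times and $\dd'=s$ at the other times. Since $\dd\les s$, H\"older's inequality and \eqref{str} give
\begin{equation}\label{davg}
\|\dd'\|_J\les\ep^\eta,\qquad\text{where }\|g\|_J^2=\frac1{|J|}\int_J|g|^2dt .
\end{equation}

\subsection{Proof of proposition \ref{expand}}

Use \eqref{m3} at good times and \eqref{crude} at the others. Everywhere on $J$ we get
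$$\mu=sP(1+O(\nu))+O(\dd'),\qquad\|S\|_1\le\|\Xi\|_1|P|+C\dd' .$$
Write Duhamel's formula from the time $t_1$ and pair it with $\vartheta_\rho$. Since $\|e^{i\tau\Delta}\vartheta_\rho\|_4\les\rho^{-3/2}$, the term $F$ contributes $O(\ep\rho^{-3/2})=O(\ep^\eta)$ by \eqref{crude}. Thus
$$|\mu(t)-\mathcal W(t_1,t)|\le C\int_{t_1}^t\frac{\|S(t')\|_1}{t-t'+\rho^2}\,dt'+O(\ep^\eta),$$
where $C$ is absolute. The kernel has mass $O(\nu)s$. By \eqref{wind}, \eqref{davg} and Young's inequality,
$$\|P-bp\|_J\le O(\sqrt\nu)\,p+O(\nu)\|P\|_J+O(\ep^\eta).$$
Hence
\begin{equation}\label{Pavg}
\|P-bp\|_J=O(\sqrt\nu)\,p .
\end{equation}

Let $J'$ be the set of $t\in[t_*,t_2]$ with $\tilde\ep(t)\ge\tilde\ep(t_2)/2$. By \eqref{Pavg}, the function $a-\kappa_0\Pi(\tilde\ep)$ changes on $J'$ by $O(\sqrt\nu)\Pi(\ep)$. All times in $J'$ are good, and $\la\approx\ep p$ there. By \eqref{m2}, \eqref{davg} and \eqref{Pavg}, $\|V\|_2^2$ changes on $J'$ by at most
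$$Cp^{-1}\big(s^{-1/2}\|P\|_J^2+\|\dd'\|_J\big)\les s^{-1/2}p .$$
These bounds hold with $t_2$ replaced by any earlier time in $[t_*,t_2]$. We sum them over dyadic values of $\tilde\ep$. The first sum is geometric, and for $\nu$ small it gives the bound for $a$ in \eqref{exp}. The second sum is $O(\int_{s_0}^\infty s_0s^{-5/2}ds)=O(s_0^{-1/2})$, independently of $\ep_*$.

So \eqref{boot2} is improved. By \eqref{str} and the continuation criterion, the solution cannot break down while \eqref{boot2} holds. \qed

\section{Proof of the theorem}

\subsection{The alternative}\label{alt}

Let $u_0\in\U$ and $A=-a/\kappa_0$. We use the continuous branch of $\arg A$ with $|\arg A(0)|\le11\theta$. We follow the solution until the first time at which $|\arg A|=3\pi/4$, if there is one, and we call it the turning time.

For $\tau$ not later than the turning time, define $T(\tau)>\tau$ by $\Pi(T(\tau)-\tau)=|A(\tau)|$. We claim that proposition \ref{collapse} applies on $[0,\tau]$ with $T=T(\tau)$, for a constant $C_0$ that depends only on $\kappa_0$.

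This is true for $\tau=0$. Suppose it is true at some $\tau$ with the constant $2C_0$. Then \eqref{concl} gives, for $t\le\tau$,
$$A(t)=A(\tau)+(1+\mathsf r)\big(\Pi(T-t)-\Pi(T-\tau)\big),\qquad|\mathsf r|\le2\theta .$$
Since $|\arg A(\tau)|\le3\pi/4$, the two terms cannot cancel. Hence $|A(t)|\approx\Pi(T-t)$ with absolute constants. At $t=0$ this also gives $T\approx t_0$. The claim follows by continuity in $\tau$.

Therefore, up to the turning time,
\begin{equation}\label{cone}
|\arg(-\dot A)|\le\arcsin\theta,\qquad s_0A(t)=t_0-t+O(\theta t_0).
\end{equation}
For the second formula we used that $s_0p=1+o(1)$ if $t_0/s_0\le\ep\les t_0$, and $s_0p\le1$ for smaller $\ep$. There are two cases.

{\it The turning time $t_*$ exists.} Then $t_*=t_0+O(\theta t_0)$, and proposition \ref{expand} applies. The solution is smooth on $[0,2t_0]$. Formulas \eqref{cone} and \eqref{exp} give \eqref{line}. After $t_*$ we have $\mathrm{Re}\,A<0$. So $u_0\in\U_\pm$ if $\arg A(t_*)=\pm3\pi/4$.

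{\it The solution breaks down first}, at a time $T$. Then $T(\tau)-\tau\to0$ along a sequence $\tau\to T$, since otherwise \eqref{reg} would bound $\nabla u$. In the limit, \eqref{H} holds on $[0,T)$. Proposition \ref{collapse} gives \eqref{profile}, and $T=t_0+O(\theta t_0)$ by \eqref{cone}.

Together with lemma \ref{bubble}, this proves (i) and (ii). The sets $\U_\pm$ are open by continuity of the flow. We also record the following criterion:
\begin{equation}\label{crit}
\text{if }\pm\arg A(t)\ge5\theta\text{ at a time before the turning time, then }u_0\in\U_\pm .
\end{equation}
Here ``before the turning time'' includes all times of existence when there is no turning time. Indeed, by \eqref{cone} the function $\pm\arg A$ increases from then on. Moreover $A$ stays in a closed cone with vertex $A(t)$ that does not contain $0$, so the second case is excluded. In particular $u^{\pm10\theta}\in\U_\pm$.

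\subsection{The linearized flow}

Let $u_0\in\B$ blow up at the time $T$, and let $\ep=T-t$. For any solution put
$$\Omega=A/\Pi(\ep)-1 .$$
For $u$ itself, integrating \eqref{concl} up to $T$ gives $|\Omega|\le2\theta$ on $[0,T)$.

Fix $t_2=T-t_0^2$. After this time $X\le2s^{1/4}p/\ep$. For $h=(h_0,h_1)\in\R^2\times\C$, let $u^h$ be the solution whose value at $t_2$ is the projection on $S^2$ of
$$u+h_0\cdot\nabla u+h_1V/p .$$
For $h$ in a small ball $\mathcal P$ around $0$, this solution exists on $[0,t_2]$, its datum lies in $\U$, and $|\Omega|<1/4$ on $[0,t_2]$.

\begin{lemma}\label{trans}
If $\mathcal P$ is small enough, the following holds. Let $h\in\mathcal P$ and $t_2\le t_*<T$. Suppose that $u^h$ is smooth, with $|\Omega|\le1/4$, on $[t_2,t_*]$. Then the differential of $h\mapsto(a,\zeta)(t_*)$ is invertible, and its inverse has norm at most $C(T-t_*)^{-1/2}$.
\end{lemma}

\begin{proof}
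Section 3 applies to $u^h$. Let $Y$ be the derivative of $u^h$ in a unit direction $h'$. With $\chi'=\chi(|z-\xi|/(\ep L^{1/2}))$, define
$$N_0=\Big(\int\chi^\rho\langle iY,\partial_ju\rangle\Big)_{j=1,2},\qquad N_1=p\,\frac{\int\chi'\,Y\bar V}{\int\chi'|V|^2},\qquad N=|(N_0,N_1)|,\qquad n=\frac Np .$$
We prove \eqref{bootY} for this $n$ by continuity. So assume that it holds on a subinterval starting at $t_2$.

{\it The form of $Y$ in the core.} Let $f=\ell\,dv(Y)$ on the disc $|y|\le L^2$. By \eqref{reg}, $|f|\les n\ep^{-\nu}\jy$. Also
$$|\partial_{\bar y}f|\les\la^2\jy^3(|\gamma_Y|+|Y||\beta|).$$
By \eqref{gam} with $q=4$, the Cauchy transform of $\partial_{\bar y}f$ is $O(n\ep^{1/3})$. Cauchy's estimates for the holomorphic remainder give
$$f=d_0+d_1y+O(n\ep^{-\nu}L^{-2}\jy^2)=d_0+d_1y+o(N)\jy\qquad\text{in }\mathcal C .$$
Insert this and \eqref{core} in the definitions of $N_0$ and $N_1$. In $N_0$, the term $d_1y$ drops out to leading order by symmetry, and the complement of $\mathcal C$ contributes $O(n\ep^{-\nu}/L)$. In $N_1$, the denominator is comparable to $p^2s$. Writing $|d|=|d_0|+|d_1|$, we find
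$$|N_0|=4\pi|d_0|+o(N+|d|),\qquad N_1=pd_1/c_1+o(N+|d|).$$
Since $|c_1|\approx p$, it follows that $|d|\approx N$. Hence $|Y|\les n/(\ep\jy)$ in $\mathcal C$. By \eqref{var2},
\begin{equation}\label{low}
|a'(Y)|+|\zeta'(Y)|\gtrsim N .
\end{equation}

{\it The variation of $N$.} By \eqref{lin}, two linearized solutions satisfy
$$\partial_t\langle iY,Z\rangle=\mathrm{div}\big(\langle Y,\DD Z\rangle-\langle\DD Y,Z\rangle\big).$$
Take $Z=\partial_ju$ and move all derivatives off $Y$. By \eqref{outer}, $|\dot N_0|\les n\rho^{-1}\ep^{-C\nu}=o(N/\ep)$.

On the support of $\chi'$ we have $\|Y\|_{L^2}\les Ns^{1/2}$ and $\|V\|_{L^2}\les ps^{1/2}$. On the support of $\partial_t\chi'$ these norms are $O(N)$ and $O(p)$. Direct differentiation therefore gives
$$|\dot N_1|\les\frac{NX}{ps^{1/2}}+\frac N{s\ep}\les\frac N{s^{1/4}\ep}.$$
Thus $|\dot n|=o(n/\ep)$.

{\it Closing the argument.} Lemma \ref{energy} now applies. By \eqref{L2}, \eqref{core} and \eqref{out}, $|\frac d{dt}\|Y\|_2^2|\les n^2/\ep$. The integral of this bound is $o(n^2\ep^{-2\nu})$, since $n\ep^{-\nu/2}$ increases with $t$. So both bounds in \eqref{bootY} are improved, provided that they hold at $t_2$ with a factor $1/2$.

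Consider $t=t_2$ and $h=0$. Then $Y=h_0'\cdot\nabla u+h_1'V/p$. The expansion above holds with $|d_0|=|h_0'|$, $d_1=h_1'c_1/p$ and error $o(1)\jy$. Hence $N\approx1$ and $\|Y\|_2\les n$. By \eqref{lin},
$$\|\sigma_Y\|_2\les\|\DD V\|_2+p^{-1}\big(\|\sigma\|_2+\||V||\alpha||\beta|\|_2\big)=o(nX).$$
By continuity at the fixed time $t_2$, the required bounds hold for all $h\in\mathcal P$. Finally, $|\dot n|=o(n/\ep)$ gives $N\gtrsim\ep^{1/2}$, and \eqref{low} proves the lemma.
\end{proof}

\subsection{End of the proof}

We prove (iii). Let $u_0\in\B$, and take $t_*$ close to $T$, with $\ep_*=T-t_*$. Let $\mathcal T$ be the set of $h\in\mathcal P$ that satisfy the hypothesis of lemma \ref{trans}. It is closed in $\mathcal P$, by \eqref{reg} and continuity of the flow. For $h\in\mathcal T$, \eqref{concl} gives
$$|\ep\dot\Omega-\Omega|\le2\theta .$$
So $|\Omega|$ is strictly increasing whenever it equals $1/4$, and therefore $|\Omega|<1/4$ before $t_*$. Consequently every $h\in\mathcal T$ with $|\Omega(t_*)|<1/4$ is an interior point of $\mathcal T$.

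Consider the segment of values of $(\Omega,\zeta)(t_*)$ that starts at the value for $h=0$, keeps $\zeta$ fixed, and ends at $\Omega=\pm i/4$. In the variables $(a,\zeta)$ it has length $O(\ep_*)$. By lemma \ref{trans} and the inverse function theorem, it lifts to a path in $\mathcal T$ starting at $0$. The lift has length $O(\ep_*^{1/2})$, so it stays in $\mathcal P$ and reaches the end of the segment.

At its endpoint $h_\pm$ we have $\arg A(t_*)=\pm\arctan(1/4)$, and the turning time has not occurred. By \eqref{crit}, $u^{h_\pm}(0)\in\U_\pm$. As $t_*\to T$ we have $h_\pm\to0$. Thus $u_0\in\partial\U_+\cap\partial\U_-$. Conversely, $\partial\U_\pm\subset\B$ because $\U_+$ and $\U_-$ are open and disjoint. Since $\U$ is connected, $\B$ is not empty.

It remains to prove (iv). The solutions $u^j$ have bounded energy and $\|u^j_t\|_2\le1$ on $[0,2t_0]$. A subsequence therefore converges in $C([0,2t_0],L^2_{loc})$. The limit is a weak solution, since the equation can be written $u_t=\mathrm{div}(u\times\nabla u)$. It coincides with $u$ before $T$.

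Let $t_*^j$ be the turning time of $u^j$, and let $T^j=t_*^j+\ep_*^j$ be the corresponding value of $T(\tau)$. For fixed $\tau<T$ and large $j$ we have $t_*^j>\tau$. By subsection \ref{alt},
$$\Pi(T^j-\tau)\approx|a^j(\tau)|\approx\Pi(T-\tau).$$
Hence $t_*^j\to T$ and $\ep_*^j\to0$.

For fixed $t>T$, \eqref{exp} bounds $\la^j(t)$ from below. So $u^j(t)-k$ is bounded in $H^2$ and converges in $H^1_{loc}$. The energy outside a disc of radius $R$ is uniformly small, because its smoothly truncated version has time derivative $O(\|V\|_2\|\nabla u\|_2/R)$. Thus the limit has energy $E(u_0)$. Passing to the limit in \eqref{exp} gives the formula for $a(t)$ when $t>T$. For $t<T$ it is the bound $|\Omega|\le2\theta$. This completes the proof of theorem \ref{main}. \qed

\end{document}
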